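\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\bar{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Condition R on star-shaped domains]{Global irregularity of the Bergman projection on star-shaped pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 2$ we construct a smooth bounded pseudoconvex domain in $\C^n$ which is strictly star-shaped, has polynomially convex closure, and does not satisfy Condition R. Such domains can be taken arbitrarily $C^\infty$-close to a convex domain. More generally, Condition R can be destroyed by a $C^{1,\alpha}$-small perturbation of any smooth bounded pseudoconvex domain, and by a $C^\infty$-small one if the Levi form vanishes to infinite order at a single point.
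\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth bounded pseudoconvex domain $\Omega\subset\C^n$, $n\geq 2$, and write $P_\Omega$ for the orthogonal projection of $L^2(\Omega)$ onto the Bergman space $A^2(\Omega)$. One says that $\Omega$ satisfies \emph{Condition R} if $P_\Omega$ maps $C^\infty(\overline\Omega)$ to itself. This is the hypothesis under which Bell and Ligocka \cite{BL} extend biholomorphic maps smoothly to the boundary. Where it fails, the $\dbar$-Neumann problem is not globally regular either.

This paper is concerned with the following problem. Can Condition R fail on a domain of simple shape, such as a star-shaped domain, or one whose closure is a polynomially convex ball? Can it fail arbitrarily close to a convex domain?

Condition R holds on domains of finite type \cite{Ko2,Ca}, on domains with transverse symmetries \cite{Ba1}, and, by a theorem of Boas and Straube \cite{BS1}, on all convex domains. It also holds when the points of infinite type lie in a suitable submanifold of the boundary on which a certain de Rham class vanishes \cite{BS2}. Barrett \cite{Ba2} showed that the germ of the boundary at a point never obstructs an estimate in a given Sobolev norm.

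The basic negative results concern the worm domains of Diederich and Forn\ae ss \cite{DF}. Following work of Kiselman \cite{Ki}, Barrett \cite{Ba3} proved that Sobolev estimates fail there, and Christ \cite{Ch} proved that Condition R fails. Higher dimensional worms are studied in \cite{BaS,CD}. The boundary of a worm contains a complex annulus along which the normal vector turns, and this annulus generates the fundamental group of the domain. We know of no earlier counterexample that is star-shaped or close to a convex domain.

We show that the global shape of the worm is not needed, even in $\C^2$. Our main result (Theorem \ref{main}) says that every smooth bounded pseudoconvex domain is a $C^{1,\alpha}$-limit, for all $\alpha<1$, of smooth pseudoconvex domains without Condition R. If the Levi form vanishes to infinite order at one boundary point, the limit can be taken in $C^\infty$. The approximating domains are strictly pseudoconvex outside an annulus of arbitrarily small diameter. Both questions above therefore have the answer yes (Corollary \ref{star}). As a further consequence, on strictly star-shaped circular domains in $\C^2$, Condition R survives all small pseudoconvex perturbations exactly when the domain is of finite type (Corollary \ref{stable}). We do not obtain such a characterization for general domains.

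The main step is to place a closed complex annulus in a nearly flat piece of boundary. Its projection to a complex tangent line is a figure eight. We then make the normal turn along it, at a rate so small that pseudoconvexity and closeness to the original domain are preserved. Christ's theorem is stated for $n=2$ and a fixed rate of turning, so we prove the version we need in Section \ref{worm}. There the limiting kernel is computed as in \cite{Ki,Ba3,BaS}, and the plan of combining an a priori estimate with scaling is Christ's.

\section{Localization of Condition R}

We begin by listing three known facts about a smooth bounded pseudoconvex domain $\Omega$. Here $N$ is the $\dbar$-Neumann operator on $(0,1)$-forms.

\begin{itemize}
\item[(A)] Every $\dbar$-closed $(0,1)$-form that is smooth on $\overline\Omega$ equals $\dbar k$ for some $k\in C^\infty(\overline\Omega)$ (Kohn \cite{Ko1}; see \cite[Chapter 6]{CS}).
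\item[(B)] For $f\in C^\infty(\overline\Omega)$ we have $P_\Omega f=f-\dbar^*N\dbar f$. The form $N\dbar f$ is smooth in $\Omega$, and smooth up to the boundary near each strictly pseudoconvex point \cite{Ko2,CS}.
\item[(C)] If $u\in C^\infty(\overline\Omega)$ is holomorphic and $m\geq 1$, then $u=P_\Omega f$ for some $f\in C^\infty(\overline\Omega)$ vanishing to order $m$ on $\partial\Omega$ (Bell \cite{Be}).
\end{itemize}

The next lemma is a standard type of cutoff argument.

\begin{lemma}\label{local}
Let $W,\Omega\subset\C^n$ be smooth bounded pseudoconvex domains, and suppose that $\partial W$ is strictly pseudoconvex outside a compact set $K\subset\partial W$. Let $\Phi:U\to U'$ be a biholomorphism defined on a neighbourhood of $K$, with $\Phi(U\cap W)=U'\cap\Omega$. If $\Omega$ satisfies Condition R, then so does $W$.
\end{lemma}

\begin{proof}
Let $f\in C^\infty(\overline W)$, $u=P_Wf$ and $\alpha=N\dbar f$. By (B), $\alpha$ and $u$ are smooth on $\overline W\setminus K$. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $K$. Then $\chi\alpha$ is in the domain of $\dbar^*$, and
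$$\chi u=f_1-\dbar^*(\chi\alpha),\qquad f_1=\chi f+[\dbar^*,\chi]\alpha .$$
The commutator is supported where $d\chi\neq 0$, so $f_1\in C^\infty(\overline W)$. The function $\dbar^*(\chi\alpha)$ is orthogonal to every $h\in A^2(U\cap W)$. Indeed, if $\chi_1\in C_c^\infty(U)$ equals $1$ near the support of $\chi$, then
$$\langle\dbar^*(\chi\alpha),\chi_1h\rangle=\langle\chi\alpha,h\dbar\chi_1\rangle=0 .$$

For $g\in L^2(U\cap W)$, let $Vg$ be the function $(g\circ\Phi^{-1})\det(\Phi^{-1})'$, extended by zero to $\Omega$. The map $V$ is an isometry and $V^*A^2(\Omega)\subset A^2(U\cap W)$. Hence $P_\Omega V(\chi u)=P_\Omega Vf_1$.

Since $u\dbar\chi$ is smooth on $\overline W$, the form $\dbar V(\chi u)$ is smooth on $\overline\Omega$. By (A) there is $k\in C^\infty(\overline\Omega)$ with $V(\chi u)-k\in A^2(\Omega)$. Therefore
$$V(\chi u)=k+P_\Omega(Vf_1-k)\in C^\infty(\overline\Omega),$$
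and $u$ is smooth near $K$ as well.
\end{proof}

\section{Slowly turning worms}\label{worm}

Let $\Psi:\R\to[0,\infty)$ be smooth, even and convex, with zero set $[-1,1]$. Define $t_0>1$ by $\Psi(t_0)=1$. On $\C^*\times\C\times\C^{n-2}$ we use coordinates $(\zeta,w,v)$ and put $t=\log|\zeta|^2$. For $\beta>0$ let
\begin{equation}\label{defW}
W=\{\rho<0\},\qquad \rho=|w|^2-2\re(we^{-i\beta t})+|v|^2+\Psi(t),
\end{equation}
and let $A=\{|t|\leq 1,\ w=0,\ v=0\}$. Note that $w\neq0$ on $W$. The following computation goes back to \cite{DF}.

\begin{lemma}\label{levi}
$W$ is a smooth bounded pseudoconvex domain, and $A$ is its set of weakly pseudoconvex boundary points. If $f$ is a local branch of $e^{-i\beta\log\zeta}$, then $|f|^2\rho$ is plurisubharmonic.
\end{lemma}

\begin{proof}
We have $\rho=|w-e^{i\beta t}|^2+|v|^2+\Psi(t)-1$ and $\Psi'(\pm t_0)\neq0$. So $W$ is a bounded domain and $d\rho\neq0$ on $\partial W$. Since $f^2=|f|^2e^{-i\beta t}$,
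$$|f|^2\rho=|fw|^2-2\re(f^2w)+|fv|^2+|f|^2\Psi(t).$$
In the coordinate $2\log\zeta$, the last term has Laplacian $|f|^2(\Psi''+\beta^2\Psi)\geq0$. Thus $|f|^2\rho$ is plurisubharmonic.

Let $X\neq0$ be a Levi null vector of type $(1,0)$ at a boundary point. Then $X(fw)=0$, $X(fv)=0$ and $(\Psi''+\beta^2\Psi)X\zeta=0$. The first two equations force $X\zeta\neq0$, so $|t|\leq1$. Tangency now reads $0=X(f^2w)=fw\,Xf$. Hence $w=0$, and $\rho=0$ gives $v=0$. Conversely, the complex annulus $A$ lies in $\partial W$.
\end{proof}

\begin{theorem}\label{irregular}
Suppose that $\beta t_0<\pi/4$ and that $\nu=\pi/(2\beta)$ is irrational. Then $W$ does not satisfy Condition R.
\end{theorem}

The proof occupies the rest of this section. We first reduce to one variable.

Let $D$ be the image of $W$ under the function $w$. It lies in $\{0<|w|<2,\ |\arg w|<3\pi/4\}$. For $w\in D$, the numbers $t\in(-t_0,t_0)$ with $\re(we^{-i\beta t})>0$ form an interval, and $2\re(we^{-i\beta t})-\Psi(t)$ is concave on it. It follows that the fibres of $W\to D$ are connected.

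Consider the closed subspace of those $u\in A^2(W)$ for which $\zeta u$ is invariant under the rotations $(\zeta,w,v)\mapsto(e^{i\theta_1}\zeta,w,e^{i\theta_2}v)$. Its elements have the form $g(w)/\zeta$ with $g$ holomorphic on $D$. Put
$$\mu=n/2,\qquad w=e^{-\tau},\qquad \tau=x+iy,\quad |y|<\pi,$$
and associate with $g(w)/\zeta$ the function $e^{-\mu\tau}g(e^{-\tau})$. Integrating in $v$ and $\arg\zeta$ identifies our subspace, up to a constant factor in the norm, with the space $H$ of holomorphic functions in $L^2(\Sigma,\omega\,dx\,dy)$. Here $\Sigma=\{\omega>0\}$ and
$$\omega(x,y)=\int_{-t_0}^{t_0}\big(2\cos(y+\beta t)-e^{-x}-e^{x}\Psi(t)\big)_+^{n-2}\,dt,$$
where $a_+^0$ means $1$ for $a>0$ and $0$ otherwise. Norms and inner products without a subscript refer to $L^2(\Sigma,\omega)$.

The weight $\omega$ is bounded, and $x>-\log2$ on $\Sigma$. The integrand vanishes unless $\Psi(t)<2e^{-x}$. Consequently, as $x\to+\infty$,
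\begin{equation}\label{weight}
\omega(x,y)\longrightarrow\omega_0(y)=\int_{-1}^1\big(2\cos(y+\beta t)\big)_+^{n-2}\,dt
\end{equation}
uniformly in $y$, and
\begin{equation}\label{width}
\sup\{|y|:x+iy\in\Sigma\}\longrightarrow y_0=\pi/2+\beta .
\end{equation}
The function $\omega_0$ is continuous, and it is positive exactly on the strip $S=\{|y|<y_0\}$. By the mean value inequality, there are $x_0>0$ and $C$ such that
\begin{equation}\label{eval}
|F(x)|\leq C\|F\|\qquad\text{for } F\in H \text{ and real } x\geq x_0 .
\end{equation}

Let $H_0$ be the space of holomorphic functions in $L^2(S,\omega_0)$, with norm $\|\cdot\|_0$. By the Paley--Wiener theorem, its elements are the integrals $F(\tau)=\int_\R e^{i\xi\tau}h(\xi)\,d\xi$ for which $\|F\|_0^2=2\pi\int|h|^2M\,d\xi$ is finite. Here, by Cauchy's beta integral,
\begin{equation}\label{M}
M(\xi)=\int_{-y_0}^{y_0} e^{-2\xi y}\omega_0(y)\,dy=\frac{\sinh(2\beta\xi)}{\beta\xi}\cdot\frac{\pi\,(n-2)!}{\Gamma(\mu+i\xi)\Gamma(\mu-i\xi)} .
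\end{equation}
The functions with $h\in C_c^\infty(\R)$ form a dense subspace $\mathcal E\subset H_0$. They are entire and decrease rapidly on horizontal strips.

The zeros of $M$ in the upper half-plane are the points $i\lambda$ with $\lambda$ in
$$\Lambda=\{\nu,2\nu,3\nu,\dots\}\cup\{\mu,\mu+1,\mu+2,\dots\}.$$
Since $\nu$ is irrational, the two sets are disjoint and all these zeros are simple. Fix $s>\nu$ which is an integer multiple of $\pi/y_0=2\nu/(\nu+1)$. Both $s$ and $s/\nu$ are irrational, so $s\notin\Lambda$.

The reproducing kernel of $H_0$ at the origin is $\kappa_0(\tau)=\frac1{2\pi}\int_\R e^{i\xi\tau}M(\xi)^{-1}d\xi$. As $1/M$ decays exponentially on horizontal strips, we may move the contour to $\im\xi=s$ and obtain
\begin{equation}\label{residue}
\kappa_0(x)=\sum_{\lambda\in\Lambda,\ \lambda<s}b_\lambda e^{-\lambda x}+O(e^{-sx})\quad(x\to+\infty),\qquad b_\lambda\neq0 .
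\end{equation}
We will show that Condition R would force $b_\nu=0$.

Put $\varphi=e^{-2isy}$. Our choice of $s$ gives $\varphi=1$ on both edges of $S$. In terms of $h$, the Toeplitz operator on $H_0$ with symbol $\varphi$ is multiplication by $M(\xi+is)/M(\xi)$. This quotient has no real zeros, and by Stirling's formula its modulus tends to $1$ as $\xi\to\pm\infty$. Therefore
\begin{equation}\label{model}
\|F\|_0\leq C\sup\{|\langle\varphi F,E\rangle_0|:E\in\mathcal E,\ \|E\|_0\leq1\},\qquad F\in H_0 .
\end{equation}

\begin{lemma}\label{limit}
Let $F_k$ be bounded in $H$ and let $b_k\to+\infty$. Then a subsequence of $F_k(\cdot+b_k)$ converges locally uniformly on $S$ to some $F\in H_0$. Along it, for every $E\in\mathcal E$ and every bounded continuous function $a(y)$,
$$\langle aF_k,E(\cdot-b_k)\rangle\to\langle aF,E\rangle_0,\qquad\|E(\cdot-b_k)\|\to\|E\|_0 .$$
\end{lemma}

\begin{proof}
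The first claim follows from \eqref{weight}, Montel's theorem and Fatou's lemma. By dominated convergence, $|E|^2\omega(\cdot+b_k)\to|E|^2\omega_0$ in $L^1$. This gives the convergence of the norms. Together with the Cauchy--Schwarz inequality, it also shows that the complement of a large compact subset of $S$ contributes arbitrarily little to the translated inner products. On compact subsets the convergence is uniform.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma,\omega)$ onto $H$, and put $TF=\Pi(\varphi F)$. The following a priori estimate is the heart of the section.

\begin{lemma}\label{apriori}
There is $C$ such that $\|F\|\leq C(\|TF\|+\|e^{-s\tau}F\|)$ for all $F\in H$.
\end{lemma}

\begin{proof}
Otherwise there are unit vectors $F_k\in H$ with
$$\eta_k=\|TF_k\|^2+\|e^{-s\tau}F_k\|^2\to0 .$$
Fix $0<\epsilon<1$ and put $\gamma_b(\tau)=e^{-\epsilon(\tau-b)^2}$ for $b\in\R$. The constants $C$ below do not depend on $\epsilon$. On $\Sigma$ we have
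$$\epsilon^{-1/2}\leq\int_\R|\gamma_b|^2\,db\leq C\epsilon^{-1/2},\qquad\int_\R\epsilon(x-b)^2|\gamma_b|^2\,db\leq C\epsilon^{-1/2}.$$
Hence the inequality
$$\epsilon\|(x-b)\gamma_bF_k\|^2+\eta_k^{-1}\big(\|\gamma_bTF_k\|^2+\|\gamma_be^{-s\tau}F_k\|^2\big)\leq C\|\gamma_bF_k\|^2$$
holds after integration in $b$, and so it holds for some $b=b_k$. Let $G_k=\gamma_{b_k}F_k/\|\gamma_{b_k}F_k\|$. Then
\begin{equation}\label{tight}
\|(x-b_k)G_k\|^2\leq C/\epsilon,\qquad\|e^{-s\tau}G_k\|\to0,
\end{equation}
and these two facts force $b_k\to+\infty$.

Since $\gamma_bH\subset H$, we have $\Pi(\bar\gamma_b\varphi F)=\Pi(\bar\gamma_bTF)$. Also $|\gamma_b-\bar\gamma_b|\leq4\pi\epsilon|x-b||\gamma_b|$ on $\Sigma$. Thus
$$\|T(\gamma_bF)\|\leq\|\gamma_bTF\|+4\pi\epsilon\|(x-b)\gamma_bF\|,$$
which gives $\limsup\|TG_k\|\leq C\sqrt\epsilon$. Pass to a subsequence as in Lemma \ref{limit}, with $G_k(\cdot+b_k)\to G$. That lemma and \eqref{model} yield $\|G\|_0\leq C\sqrt\epsilon$.

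Now write
$$1=\langle TG_k,G_k\rangle+\int_\Sigma(1-\varphi)|G_k|^2\omega .$$
By \eqref{tight}, the part of the integral where $|x-b_k|>R$ is uniformly small for large $R$. Take $y_1<y_0$ close to $y_0$. Where $|x-b_k|\leq R$ and $|y|>y_1$, the factor $1-\varphi$ is small for large $k$, by \eqref{width} and because $\varphi(\pm y_0)=1$. On the remaining rectangle the translates of $G_k$ converge uniformly. So the upper limit of the modulus of the integral is at most $2\|G\|_0^2$. We arrive at $1\leq C\sqrt\epsilon$, which is false for small $\epsilon$.
\end{proof}

Let $\mathcal P\subset H$ be the span of the functions $e^{-(\mu+j)\tau}$, where $j\geq 0$ is an integer with $\mu+j<s$. These functions correspond to $w^j/\zeta$. For $u\in H$ put
$$\|u\|_*=\sup\{|\langle u,E\rangle|:E\in H,\ \|e^{-s\tau}E\|\leq1\}\in[0,\infty].$$

\begin{lemma}\label{remainder}
There is $C$ such that $\|F\|\leq C\|p+e^{-s\tau}F\|_*$ for all $p\in\mathcal P$ and $F\in H$.
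\end{lemma}

\begin{proof}
The distance to $\partial W$ is at most $|w|$. So by (C) we can write $w^j/\zeta=P_Wf$ with $|f|\leq C|w|^s$. It follows that $\|\cdot\|_*$ is finite on $\mathcal P$, and hence $\|p\|_*\leq C\|p\|$.

The space $e^{-s\tau}H$ is dense in $H$, as it contains $e^{-\epsilon\tau^2}H$ for all $\epsilon>0$. Since $\langle e^{-s\tau}F,E\rangle=\langle\varphi F,e^{-s\tau}E\rangle$, we get $\|e^{-s\tau}F\|_*=\|TF\|$. Finally $\|u\|\leq C\|u\|_*$ for all $u\in H$, because $e^{-s\tau}$ is bounded on $\Sigma$. For $u=p+e^{-s\tau}F$, Lemma \ref{apriori} now gives
$$\|F\|\leq C(\|u\|_*+\|p\|).$$

It remains to prove that $\|p\|\leq C\|u\|_*$. If this is false, there are $p_k,F_k$ with $\|p_k\|=1$ and $\|p_k+e^{-s\tau}F_k\|_*\to0$. The $F_k$ are then bounded. Taking weak limits, we find $p=-e^{-s\tau}F$ with $0\neq p\in\mathcal P$ and $F\in H$. By \eqref{eval}, $p(x)=O(e^{-sx})$ as $x\to+\infty$, which is impossible.
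\end{proof}

\begin{proof}[Proof of Theorem \ref{irregular}]
Assume that $W$ satisfies Condition R. For real $\sigma\geq x_0$, let $k_\sigma\in H$ be the reproducing kernel at $\sigma$, and write $k_\sigma=e^{-\mu\tau}g(e^{-\tau})$. The Bergman kernel of $W$ at the point $(1,e^{-\sigma},0)$ is the projection of a radial bump function, so it lies in $C^\infty(\overline W)$. Multiplying it by $\zeta$ and averaging over the rotations gives a nonzero multiple of $g(w)$. Hence all derivatives of $g$ are bounded on $D$.

If $x+iy\in\Sigma$ and $0\leq c\leq 1$, then $x+icy\in\Sigma$, as one sees on replacing $t$ by $ct$ in the definition of $\omega$. Also $(0,2)\subset D$. So each $w\in D$ can be joined to $0$ within $D$ by a circular arc and a segment, of total length at most $(1+\pi)|w|$. Taylor's formula along this path shows that, for every $m$, the function $g$ differs from a polynomial by $O(|w|^m)$ on $D$. As $s-\mu$ is not an integer, we conclude that
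$$k_\sigma=p_\sigma+e^{-s\tau}F_\sigma,\qquad p_\sigma\in\mathcal P,\quad F_\sigma\in H .$$

By \eqref{eval}, $\|k_\sigma\|\leq C$ and $\|k_\sigma\|_*\leq Ce^{s\sigma}$. Lemma \ref{remainder} and \eqref{eval} therefore give
$$|k_\sigma(\sigma+x)-p_\sigma(\sigma+x)|\leq Ce^{-sx},\qquad x\geq0,$$
with $C$ independent of $\sigma$.

By Lemma \ref{limit}, $k_\sigma(\cdot+\sigma)$ converges along some sequence $\sigma\to\infty$ to an element of $H_0$ which reproduces the value at $0$ of every $E\in\mathcal E$. This element is $\kappa_0$. The functions $p_\sigma(\cdot+\sigma)$ lie in the finite dimensional space $\mathcal P$ and are uniformly bounded on $[0,1]$, so a subsequence converges to some $p\in\mathcal P$. Thus $\kappa_0(x)=p(x)+O(e^{-sx})$. This contradicts \eqref{residue}, since $\nu<s$ and $b_\nu\neq0$.
\end{proof}

\section{Small annuli in the boundary}

We say that $\Omega=\{r<0\}$ is a \emph{$C^k$-limit} of a class of domains if, on a fixed neighbourhood of $\overline\Omega$, the smooth defining function $r$ is a $C^k$-limit of defining functions of domains in the class. This does not depend on the choice of $r$. We use $C^{1,\alpha}$-limits and $C^\infty$-limits in the same sense.

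\begin{defin}
For an open set $B\subset\C^n$, let $\mathcal I(B)$ be the class of smooth bounded pseudoconvex domains which do not satisfy Condition R, and whose weakly pseudoconvex boundary points form a closed complex annulus contained in $B$.
\end{defin}

Our annuli will be cut out of the curve $Z^2=1+e^U$. The part of this curve over the segment $U\in[-\pi i,\pi i]$ is an embedded circle. Its projection to the $Z$-plane is the figure eight $|Z^2-1|=1$.

\begin{lemma}\label{annulus}
There is a holomorphic embedding $\zeta\mapsto(z(\zeta),u(\zeta))$ of the annulus $\{1/2<|\zeta|<2\}$ into the curve $Z^2=1+e^U$, with $z'\neq0$ and $|u|<4$. It maps $\{|t|\leq1\}$ onto $\{Z^2=1+e^U,\ U\in E\}$, where $E$ is a compact convex set.
\end{lemma}

\begin{proof}
Let $u=\frac{\pi i}2(\zeta+\zeta^{-1})$. Then $|u|<5\pi/4$, and the image $E$ of $\{|t|\leq1\}$ is a filled ellipse. The function
$$-\frac{\pi^2(1+e^U)}{4(U^2+\pi^2)}$$
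is holomorphic and zero-free on $|U|<3\pi$, so it has a holomorphic square root $h$ there. Put $z=(\zeta-\zeta^{-1})h(u)$. Since $u^2+\pi^2=-\frac{\pi^2}4(\zeta-\zeta^{-1})^2$, we have $z^2=1+e^u$.

The value of $u$ determines the pair $\{\zeta,\zeta^{-1}\}$. Moreover $z(\zeta^{-1})=-z(\zeta)$, and $z$ vanishes only at $\pm1$. This proves injectivity and the description of the image. Finally, $z'(\pm1)=2h(\pm\pi i)\neq0$, while $2zz'=e^uu'\neq0$ at all other points.
\end{proof}

\begin{prop}\label{insert}
Let $\Omega_0=\{r_0<0\}$ be a smooth bounded domain. Suppose that $r_0$ is plurisubharmonic on an open set $G$ and that $\partial\Omega_0\setminus G$ is strictly pseudoconvex. Suppose also that near some $q\in\partial\Omega_0\cap G$ we have $r_0=\re Q$, with $Q$ a holomorphic polynomial. Then $\Omega_0$ is a $C^\infty$-limit of $\mathcal I(B)$ for every neighbourhood $B$ of $q$.
\end{prop}

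\begin{proof}
We may assume that $q=0$, $Q(0)=0$ and $\partial Q/\partial z_2(0)\neq0$. Shrink $B$ to a ball centred at $0$ with $\overline B\subset G$, such that near $\overline B$ we have $r_0=\re Q$ and $(z_1,Q,z_3,\dots,z_n)$ is a coordinate system. We make three perturbations, with coefficients $\eta,\kappa,\beta>0$ chosen in this order. Each can be taken arbitrarily small once the previous ones are fixed.

\emph{Step 1: the annulus.} Use on $B$ the coordinates
$$Z=z_1/\epsilon,\qquad U=-Q/\eta,\qquad v=(z_3,\dots,z_n).$$
Fix $\epsilon>0$ so small that for all small $\eta$ the set
$$K=\{Z^2=1+e^U,\ U\in E,\ v=0\}$$
of Lemma \ref{annulus} fits inside $B$. It is cut out of $\overline B$ by the vanishing of entire functions and by the condition that a polynomial take values in a compact convex set. So $K$ is polynomially convex.

Since $z'\neq0$, the equations
$$Z=z(\zeta),\qquad U=u(\zeta)+w$$
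define holomorphic coordinates $(\zeta,w,v)$ on a neighbourhood $V\subset B$ of $K$. In these coordinates $K$ is the annulus $A$ of Section \ref{worm}.

Let $\ell$ be a smooth subharmonic function on $\C$ which equals $\log|Z^2-1|$ where $|Z^2-1|>e^{-5}$. A regularized maximum of $\log|Z^2-1|$ and $-6$ will do. Put
$$r_1=r_0+\eta\,\ell(z_1/\epsilon).$$
This function is plurisubharmonic on $G$, and on $V$ we have
$$r_1=\eta\big(\log|z(\zeta)^2-1|-\re U\big)=-\eta\re w .$$

\emph{Step 2: strict pseudoconvexity away from the annulus.} Choose neighbourhoods $V_0\Subset V_1\Subset V$ of $K$, and $\vartheta\in C_c^\infty(V)$ equal to $1$ on $V_1$. By polynomial convexity there is a smooth strictly plurisubharmonic function $\lambda$ on $\C^n$ with $\lambda<0$ on $K$ and $\lambda>0$ outside $V_0$ \cite[Theorem 2.6.11]{Ho}. Let $\theta$ be a smooth convex function which vanishes on $(-\infty,0]$ and has $\theta'>0$ on $(0,\infty)$. Let $\psi\geq0$ be smooth, even and convex with zero set $[-1,1]$. For a large constant $L$, the function
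$$\chi=\vartheta\cdot\big(|w|^2+|v|^2+\psi(t)\big)+L\,\theta(\lambda)$$
is plurisubharmonic on $\C^n$, and strictly so where $\lambda>0$.

Put $r_2=r_1+\kappa\chi$. For small $\eta$ and $\kappa$, the hypersurface $\{r_2=0\}$ is smooth and is strictly pseudoconvex outside $V_0$. In $G\setminus V_0$ this holds because $r_2$ is strictly plurisubharmonic. Outside $G$ it holds because strict pseudoconvexity is an open condition.

\emph{Step 3: turning the normal.} Put
$$r_3=r_2+\eta\,\vartheta\,\re\big(w(1-e^{-i\beta t})\big),\qquad\Omega=\{r_3<0\}.$$
For small $\beta$, the boundary of $\Omega$ is still smooth and strictly pseudoconvex outside $V_0$. Let $a=\eta/(2\kappa)$, and define $\rho$ and $W$ by \eqref{defW} with $\Psi=\psi/a^2$. Then on $V_1$
\begin{equation}\label{germ}
r_3=\kappa a^2\rho(\zeta,w/a,v/a)+\kappa L\,\theta(\lambda).
\end{equation}

Multiply \eqref{germ} by $|f|^2$, with $f$ as in Lemma \ref{levi}. The first term becomes plurisubharmonic. For the second, note that $\partial\log|f|^2=-i\beta\,d\zeta/\zeta$. Writing $\mathcal L$ for the complex Hessian, we have on $V_1$
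$$\mathcal L\big(|f|^2\theta(\lambda)\big)(X)\geq|f|^2\theta'(\lambda)\Big(\mathcal L\lambda(X)-2\beta\,|X\lambda|\,|X\zeta|/|\zeta|\Big).$$
For small $\beta$ this is positive wherever $\lambda>0$ and $X\neq0$. Where $\lambda\leq0$, the function $\theta(\lambda)$ vanishes with all its derivatives, so the Levi form of $\partial\Omega$ is that of $\partial W$. By Lemma \ref{levi}, $\Omega$ is pseudoconvex and its set of weakly pseudoconvex points is $K$.

Finally, $\Psi$ does not depend on $\beta$, so we may choose the small number $\beta$ with $\beta t_0<\pi/4$ and $\pi/\beta$ irrational. Near $K$ we have $\lambda<0$, and \eqref{germ} identifies $\Omega$ near $K$ with $W$ near $A$. By Theorem \ref{irregular} and Lemma \ref{local}, $\Omega$ does not satisfy Condition R.
\end{proof}

\section{Domains without Condition R}

To apply Proposition \ref{insert} we have to flatten a piece of the boundary. We will use the following elementary normal form.

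\begin{lemma}\label{normal}
Suppose that the Levi form of $\partial\Omega$ vanishes to infinite order at $p$. Then for every $m$ there is a holomorphic polynomial $w$ such that $\Omega$ has a local defining function $\re w+O(|z-p|^m)$.
\end{lemma}

\begin{proof}
Take coordinates $(z',w)$ centred at $p$ in which $\Omega$ is given by $\re w+\phi(z',\im w)<0$, with $\phi$ vanishing to order $d\geq2$ at the origin. For $d=2$, affine coordinates will do. The Levi matrix equals $(\partial^2\phi/\partial z_j\partial\bar z_k)$ up to terms of order $2d-3\geq d-1$. So the homogeneous part of $\phi$ of degree $d$ is pluriharmonic in $z'$. It can therefore be written as $\re h(z',\im w)$, with $h$ a homogeneous holomorphic polynomial of degree $d$.

On the boundary, $-iw=\im w$ up to terms of order $d$. Hence replacing $w$ by $w+h(z',-iw)$ increases $d$ by at least one. Repeat this finitely many times.
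\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$, $n\geq2$, be a smooth bounded pseudoconvex domain, and let $B$ be a neighbourhood of a point $p\in\partial\Omega$.
\begin{itemize}
\item[(1)] For every $0<\alpha<1$, $\Omega$ is a $C^{1,\alpha}$-limit of $\mathcal I(B)$.
\item[(2)] If the Levi form of $\partial\Omega$ vanishes to infinite order at $p$, then $\Omega$ is a $C^\infty$-limit of $\mathcal I(B)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\varrho$ be a defining function which equals $-\delta e^{-|z|^2}$ near $\partial\Omega$, where $\delta$ is the signed distance to the boundary, positive inside. By Oka's lemma $-\log\delta$ is plurisubharmonic in $\Omega$. Hence, for small $\eta>0$, the boundary of $\Omega_\eta=\{\varrho<-\eta\}$ satisfies
\begin{equation}\label{oka}
\mathcal L\varrho(X)\geq\eta|X|^2\qquad\text{for complex tangential }X .
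\end{equation}
These domains are strictly pseudoconvex and tend to $\Omega$ in $C^\infty$. Choose $q\in\partial\Omega_\eta$ with $|q-p|\leq C\eta$.

We first describe the flattening. Let $r$ be a defining function of $\Omega_\eta$, bounded in $C^2$ and with $|dr(q)|$ bounded below. Suppose that on the ball $G=\{|z-q|<\epsilon\}$ we have $r=\re Q+R$, where $Q$ is a holomorphic polynomial, $R$ is plurisubharmonic, and
\begin{equation}\label{bounds}
c\eta|z-q|^2\leq R\leq C\eta|z-q|^2,\qquad|\nabla^jR|\leq C_j\eta\,\epsilon^{2-j}\quad(j\geq0).
\end{equation}
Let $\chi$ be a smooth convex function which is constant on $(-\infty,1/4]$ and satisfies $\chi(x)=x$ for $x\geq1$. Put $b=c\eta\epsilon^2/4$, and define
$$r_0=\re Q+b\,\chi(R/b)\ \text{ on }G,\qquad r_0=r\ \text{ elsewhere}.$$
The two formulas agree for $\epsilon/2\leq|z-q|<\epsilon$. The function $r_0$ is plurisubharmonic on $G$, and
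\begin{equation}\label{cost}
\|r_0-r\|_{C^j}\leq C_j\eta\,\epsilon^{2-j}.
\end{equation}
On a ball $\{|z-q|<c'\epsilon\}$ we have $R\leq b/4$, so $r_0=\re Q+b\chi(0)$ there. For small $\epsilon$, the case $j=0$ of \eqref{cost} shows that $r_0$ changes sign on this ball. Thus $\Omega_0=\{r_0<0\}$ satisfies the hypotheses of Proposition \ref{insert} at a point of $B$, when $\eta$ and $\epsilon$ are small. It remains to choose $r$ and $\epsilon$ so that $\Omega_0$ is close to $\Omega$.

(1) Fix a small $\eta$. Let $r$ be a defining function of $\Omega_\eta$ that is strictly plurisubharmonic near $q$, and let $Q$ be its Levi polynomial at $q$. Then \eqref{bounds} holds for all small $\epsilon$, with constants depending on $\eta$ but not on $\epsilon$. By \eqref{cost} and interpolation, $\|r_0-r\|_{C^{1,\alpha}}\leq C\epsilon^{1-\alpha}$. Let $\epsilon\to0$, and then $\eta\to0$.

(2) Fix $m\geq4$. By Lemma \ref{normal} there is a smooth positive function $g$ such that, near $p$,
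$$\varrho/g=\re w+e,\qquad e=O(|z-p|^m),$$
with $w$ a holomorphic polynomial. Put
$$\epsilon=\eta^{1/(m-3)},\qquad r_\eta=(\varrho+\eta)/g,\qquad r=r_\eta+L\eta\,r_\eta^2,$$
where $L$ will be chosen independently of $\eta$. On $G$ we have $|z-p|\leq C\epsilon$. So the derivatives of order $j$ of $r_\eta-\re w=e+\eta/g$ are $O(\eta)$ for $j\leq3$, and $O(\eta\epsilon^{3-j})$ for $j>3$. The same bounds hold for $r-\re w$.

In particular, the complex Hessian of $r_\eta$ at $q$ is $O(\eta)$. By \eqref{oka} it is at least $c\eta$ on the complex tangent space. Since $|\partial r_\eta(q)|$ is bounded below, we can fix $L$ so that
$$\mathcal Lr(X)=\mathcal Lr_\eta(X)+2L\eta|Xr_\eta|^2\geq c_1\eta|X|^2$$
at $q$ for all $X\in\C^n$, with $c_1>0$ independent of $\eta$.

Let $Q$ be the sum of $w$ and the Levi polynomial of $r-\re w$ at $q$, including its constant term. Then $R=r-\re Q$ equals the Hermitian form $\mathcal Lr|_q(z-q)$ up to an error $O(\eta|z-q|^3)$, and its third derivatives are $O(\eta)$. For small $\eta$ it is therefore plurisubharmonic on $G$ and satisfies \eqref{bounds}, with constants independent of $\eta$. Now \eqref{cost} gives
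$$\|r_0-r\|_{C^{m-2}}\leq C\epsilon,$$
while $r\to\varrho/g$ in $C^\infty$ as $\eta\to0$. So $\Omega$ is a $C^{m-2}$-limit of $\mathcal I(B)$, and $m$ was arbitrary.
\end{proof}

In (1) one cannot replace $C^{1,\alpha}$ by $C^2$, since strictly pseudoconvex domains satisfy Condition R.

Call a domain $\{r<0\}$ \emph{strictly star-shaped} if $\re\sum_jz_j\,\partial r/\partial z_j>0$ on its boundary. The questions of the introduction are answered by the following corollary.

\begin{cor}\label{star}
For every $n\geq2$ there is a smooth bounded strictly star-shaped pseudoconvex domain $\Omega\subset\C^n$ on which Condition R and global regularity of the $\dbar$-Neumann operator both fail. Its closure is polynomially convex and diffeomorphic to a closed ball. One can take $\Omega$ arbitrarily $C^{1,\alpha}$-close to the unit ball. One can also take it arbitrarily $C^\infty$-close to any smooth bounded convex domain containing $0$ whose boundary contains an open piece of a hyperplane.
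\end{cor}

\begin{proof}
Smooth bounded convex domains containing $0$ are strictly star-shaped, and this property is open in the $C^1$ topology. So Theorem \ref{main} provides strictly star-shaped domains without Condition R, with the stated closeness. By (B), their $\dbar$-Neumann operators do not preserve smoothness up to the boundary.

A strictly star-shaped boundary is a smooth radial graph over the sphere, so $\overline\Omega$ is a smooth ball and $\overline\Omega=\bigcap_{c>1}c\Omega$. Star-shaped domains are Runge \cite{EK}, and a pseudoconvex Runge domain contains the polynomial hull of each of its compact subsets \cite[Theorem 2.7.3]{Ho}. Hence $\overline\Omega$ is polynomially convex.
\end{proof}

In particular, no property that is open in the $C^\infty$ topology and holds for all convex domains can imply Condition R.

Our last corollary concerns strictly star-shaped circular domains, a class that contains all smooth bounded complete Reinhardt domains. These domains satisfy Condition R by \cite{Ba1}.

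\begin{cor}\label{stable}
Let $\Omega\subset\C^2$ be a smooth bounded pseudoconvex domain which is circular and strictly star-shaped. Then Condition R holds on all pseudoconvex domains sufficiently $C^\infty$-close to $\Omega$ if and only if $\Omega$ is of finite type.
\end{cor}

\begin{proof}
Finite type in $\C^2$ means that at each boundary point some iterated commutator of complex tangential vector fields is transverse to the complex tangent space. By compactness this is an open condition, and it implies Condition R \cite{Ko2}.

Conversely, let $p\in\partial\Omega$ be of infinite type. Choose holomorphic coordinates $(z,w)$ centred at $p$ in which $z_1\partial_{z_1}+z_2\partial_{z_2}=\partial_w$. Rotations become translations of $\im w$, so the boundary has the form $\re w=\phi(z)$. Its Levi form is a nonvanishing multiple of $\Delta\phi$, and the type of $p$ exceeds the order of vanishing of $\Delta\phi$ at $0$ by two. Thus the Levi form vanishes to infinite order at $p$, and Theorem \ref{main}(2) applies.
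\end{proof}

\begin{thebibliography}{BaS}

\bibitem[Ba1]{Ba1} D.~Barrett, {\em Regularity of the Bergman projection on domains with transverse symmetries}, Math. Ann. 258 (1982), 441--446.

\bibitem[Ba2]{Ba2} D.~Barrett, {\em Regularity of the Bergman projection and local geometry of the boundary}, Duke Math. J. 53 (1986), 333--343.

\bibitem[Ba3]{Ba3} D.~Barrett, {\em Behavior of the Bergman projection on the Diederich--Forn\ae ss worm}, Acta Math. 168 (1992), 1--10.

\bibitem[BaS]{BaS} D.~Barrett, S.~\c{S}ahuto\u{g}lu, {\em Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. 61 (2012), 187--198.

\bibitem[Be]{Be} S.~Bell, {\em Biholomorphic mappings and the $\dbar$-problem}, Ann. of Math. (2) 114 (1981), 103--113.

\bibitem[BL]{BL} S.~Bell, E.~Ligocka, {\em A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. 57 (1980), 283--289.

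\bibitem[BS1]{BS1} H.~Boas, E.~Straube, {\em Sobolev estimates for the $\dbar$-Neumann operator on domains in $\C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991), 81--88.

\bibitem[BS2]{BS2} H.~Boas, E.~Straube, {\em De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\dbar$-Neumann problem}, J. Geom. Anal. 3 (1993), 225--235.

\bibitem[CD]{CD} S.~Calamai, G.~M.~Dall'Ara, {\em Higher dimensional worm domains}, preprint (2024).

\bibitem[Ca]{Ca} D.~Catlin, {\em Subelliptic estimates for the $\dbar$-Neumann problem on pseudoconvex domains}, Ann. of Math. (2) 126 (1987), 131--191.

\bibitem[CS]{CS} S.-C.~Chen, M.-C.~Shaw, {\em Partial differential equations in several complex variables}, AMS/IP Stud. Adv. Math. 19, 2001.

\bibitem[Ch]{Ch} M.~Christ, {\em Global $C^\infty$ irregularity of the $\dbar$-Neumann problem for worm domains}, J. Amer. Math. Soc. 9 (1996), 1171--1185.

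\bibitem[DF]{DF} K.~Diederich, J.~E.~Forn\ae ss, {\em Pseudoconvex domains: an example with nontrivial Nebenh\"ulle}, Math. Ann. 225 (1977), 275--292.

\bibitem[EK]{EK} A.~El Kasimi, {\em Approximation polynomiale dans les domaines \'etoil\'es de $\C^n$}, Complex Variables Theory Appl. 10 (1988), 179--182.

\bibitem[Ho]{Ho} L.~H\"ormander, {\em An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[Ki]{Ki} C.~Kiselman, {\em A study of the Bergman projection in certain Hartogs domains}, Proc. Sympos. Pure Math. 52, Part 3, Amer. Math. Soc., 1991, 219--231.

\bibitem[Ko1]{Ko1} J.~J.~Kohn, {\em Global regularity for $\dbar$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. 181 (1973), 273--292.

\bibitem[Ko2]{Ko2} J.~J.~Kohn, {\em Subellipticity of the $\dbar$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. 142 (1979), 79--122.

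\end{thebibliography}
\end{document}
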